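\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\epsilon}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{fact}{Fact}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Thin triangles and the fundamental inequality]{Thin triangles and a
strict fundamental inequality for mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
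\maketitle

\section{Introduction}
\subsection{Overview}

In this paper, we settle Vershik's problem on the fundamental inequality for
mapping class groups. Outside the few cases where the group is virtually free,
we show that entropy is strictly less than drift times growth, for every word
metric and every finitely supported random walk that can reach the whole group.
The same holds for Torelli groups and braid groups. The geometric tool is a
version, for Cayley graphs, of Duchin's principle that ``thin-framed triangles
are thin'' \cite{duchin}.

Recall that a probability measure $\mu$ on a finitely generated group $G$ is
{\em admissible} if its support generates $G$ as a semigroup. All our measures
are admissible and finitely supported. Write $Z_n$ for the product of $n$
independent samples of $\mu$, and $\mu^n$ for its law. A {\em geometric metric}
on $G$ is a pseudometric $d(g,g')=\operatorname{dist}(go,g'o)$ coming from a
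proper cocompact isometric action on a proper geodesic space with basepoint $o$.
Word metrics are the main examples. The {\em entropy}, {\em drift} and
{\em growth} are
\begin{gather*}
h=\lim_{n\to\infty}-\frac1n\sum_g\mu^n(g)\log\mu^n(g),\qquad
\ell=\lim_{n\to\infty}\frac1n\EE\, d(1,Z_n),\\
v=\lim_{r\to\infty}\frac1r\log\#\{g:d(1,g)\le r\}.
\end{gather*}
They obey Guivarc'h's {\em fundamental inequality} $h\le\ell v$
\cite{guivarch}. At time $n$ the walk is concentrated on about $e^{hn}$ elements
\cite{kv}, inside a ball of about $e^{\ell vn}$ elements. Thus equality says
that the walk samples the ball fairly on the exponential scale. Vershik
\cite{vershik} asked for which groups and generating systems this can happen.

Equality does occur: simple random walk on a free group $F_k$, or on
$F_k\times\Z$, achieves it with the standard generators. For hyperbolic groups
that are not virtually free it never occurs in a word metric (see \S1.2).
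Mapping class groups behave like hyperbolic groups in several relevant ways:
\begin{enumerate}
\item they act acylindrically on a hyperbolic space, the curve graph
\cite{mm1},\cite{bowditch};
\item random walks make linear progress there \cite{maher},\cite{mt}, and
satisfy deviation inequalities in the word metric \cite{ms};
\item pseudo-Anosov elements are generic in the balls of every word metric
\cite{choi1}, and in fact exponentially generic \cite{dy2}.
\end{enumerate}
On the other hand, the known routes to strictness are blocked:
\begin{enumerate}
\item these groups are not relatively hyperbolic, and pseudo-Anosov axes need
not be strongly contracting in a Cayley graph \cite{rv};
\item Gadre's theorem that harmonic measure is singular to Lebesgue measure
\cite{gadre} belongs to Teichm\"uller geometry, where Dehn twists are
exponentially distorted, and a word metric has no such distortion to exploit.
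\end{enumerate}

Duchin met a similar mixture of behaviors in Teichm\"uller space. Her response
was to ask for thickness only at the comparison points of a triangle, leaving
the sides free to wander. She showed that a triangle which nearly achieves
equality in the triangle inequality is then thin, with a linear bound, and she
applied this to triangles formed by a random walk. We follow that plan inside
the group. Theorem A (\S2.3) is a comparison statement at thick points, with a
conclusion both for $d$ and for the Green metric of the walk. Theorem B is the
application.

\subsection{Entropy and the Green metric}

The {\em Green metric} $d_\mu(x,y)$ is minus the logarithm of the probability
that the walk started at $x$ ever visits $y$. Its drift is $h$ \cite{bhm1}, so
the equality $h=\ell v$ says that $d_\mu$ and $vd$ grow at the same rate along
sample paths. For hyperbolic groups, Blach\`ere, Ha\"issinsky and Mathieu
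\cite{bhm2} showed (for symmetric $\mu$) that this forces $d_\mu-vd$ to be
bounded. That rigidity underlies the two results closest to ours.

\begin{theorem}[Gou\"ezel--Math\'eus--Maucourant \cite{gmm};
Dussaule--Gekhtman \cite{dg}]
Let $d$ be a word metric on $G$, and let $\mu$ be admissible and finitely
supported. Then $h<\ell v$ if $G$ is hyperbolic and not virtually free
\cite{gmm}, or if $G$ is non-elementary and hyperbolic relative to a nonempty
family of virtually abelian subgroups of rank at least two \cite{dg}.
\end{theorem}

To our knowledge, the corresponding statement for mapping class groups was open.
Let $\Sigma_{g,n}$ be the oriented surface of genus $g$ with $n$ punctures.

\begin{thmb}
Let $G$ be a finite-index subgroup of $\Mod(\Sigma_{g,n})$ with $3g-3+n\ge2$, or
the Torelli group of a closed surface of genus at least three. Then
$$h<\ell v$$
for every geometric metric and every admissible, finitely supported measure on
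$G$. More generally, this holds for each finitely generated acylindrically
hyperbolic group that contains a rail.
\end{thmb}

A {\em rail} (\S3.2) is a free abelian subgroup of rank at least two, with one
coordinate that can be changed efficiently only near the subgroup.

In other words, a random walk on the mapping class group is always confined to
an exponentially small part of the ball that it reaches. No symmetry is assumed
of $\mu$, and no integrality of $d$. Braid groups on at least four strands are
covered by Corollary~\ref{braid}.

The bound on complexity is sharp. Take simple random walk on
$PSL_2(\Z)=\Z/2*\Z/3$, generated by the three nontrivial elements of the
factors. The automorphisms of the Cayley graph fixing $1$ have two orbits on each
sphere, of comparable sizes, and so $h=\ell v$. Taking full preimages gives
equality in $SL_2(\Z)=\Mod(\Sigma_{1,1})$. We do not decide the question for all
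acylindrically hyperbolic groups; in particular we make no claim about
$\operatorname{Out}(F_k)$.

The idea of finding a contradiction inside a copy of $\Z^2$, where Green
functions carry a decaying correction that distances lack, is due to Dussaule
and Gekhtman. Their argument starts from a bound for $d_\mu-vd$ on the whole
group. Here we obtain a bound only on thick elements, so an element of $\Z^2$
must first be padded on both sides, and paths may then cut the corners. The new
point is that corner-cutting cannot make up for the correction in the most
efficient direction of a rail.

\section{Triangle comparison in the Cayley graph}

\subsection{Thick points}

From now on $G$ is a finitely generated acylindrically hyperbolic group, $d$ is a
geometric metric, and $\mu$ is admissible and finitely supported. Fix a finite
symmetric generating set $S\supset\supp\mu$, with word length $|\cdot|$. A
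{\em path} of length $n$ is a sequence $x_0,\dots,x_n$ in $G$ with
$|x_i^{-1}x_{i+1}|\le1$. Trajectories of the walk are paths.

By a theorem of Balasubramanya \cite{bala} (see also \cite{bbfs}), $G$ has a
possibly infinite generating set whose Cayley graph $X$ is quasi-isometric to a
tree and carries a non-elementary acylindrical action of $G$. Acylindricity means
that for each $r$ there is an $R$ such that, given two points at distance at
least $R$, only boundedly many elements move both by at most $r$. Adding $S$ to
the generating set preserves all of this, so we assume that paths are also edge
paths in $X$. Write $\rho$ for the metric of $X$, and
$$(y|z)_p=\tfrac12\bigl(\rho(p,y)+\rho(p,z)-\rho(y,z)\bigr).$$
The next definition uses a small constant $c>0$, to be fixed in
Fact~\ref{walk}.

\begin{definition}
Let $K\ge1$. A point $p\in G$ is {\em $K$-thick toward $y$} if there is a path
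$p=p_0,\dots,p_m=y$ with
$$\rho(p,p_i)\ge ci-K\qquad(0\le i\le m).$$
It is {\em $K$-thick between $y$ and $z$} if it is $K$-thick toward both and
$(y|z)_p\le K$. An element $g$ is {\em $K$-thick} if $1$ is $K$-thick toward both
$g$ and $g^{-1}$.
\end{definition}

The first two notions are invariant under left translation. The path need not be
geodesic, and it may stall in $X$ for a long time once it is far from $p$.

The letter $C$ denotes constants that depend on the data fixed so far and may
change from line to line. They never depend on $K$ or on the points being
considered. We write $C_\eps$ when there is also dependence on $\eps$.

\subsection{Background}

\begin{fact}\label{tree}
Since $X$ is a quasi-tree, it is hyperbolic and has the bottleneck property
\cite{manning}. So there is an integer $\Delta\ge1$ such that, for all vertices
$p,x,y,z$:
\begin{enumerate}
\item[(a)] $(y|z)_p\ge\min\{(y|x)_p,(x|z)_p\}-\Delta$;
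\item[(b)] an edge path from $y$ to $z$ has a vertex within $\Delta$ of any
prescribed vertex of any $X$-geodesic from $y$ to $z$;
\item[(c)] such a path has a vertex $w$ with $\rho(p,w)\le(y|z)_p+\Delta$.
\end{enumerate}
\end{fact}

\begin{fact}\label{track}
The metric $d$ is quasi-isometric to the word metric, and $d(1,g)\le C|g|$. Any
$x,y\in G$ are joined by a path $x_0,\dots,x_n$, which we call a {\em track},
such that
$$|j-i|\le C\bigl(d(x_i,x_j)+1\bigr)\quad\text{and}\quad
\sum_{l=1}^k d(x_{i_{l-1}},x_{i_l})\le d(x,y)+Ck$$
for all $i,j$ and all $0=i_0\le\dots\le i_k=n$. To build one, mark a geodesic at
unit intervals, replace the marks by nearby orbit points, and join consecutive
ones by words of bounded length.
\end{fact}

\begin{fact}\label{walk}
There are $c\in(0,\frac12)$ and $C$ such that, for all $n$, $t$ and $x\in G$,
$$\PP\bigl(\rho(1,Z_n)\le2cn\bigr)\le Ce^{-n/C},\qquad
\PP\bigl((x|Z_n)_1\ge t\bigr)\le Ce^{-t/C}.$$
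These are linear progress and exponential decay of shadows, valid for finitely
supported non-elementary walks on hyperbolic spaces; see
\cite[Theorem 1.2 and \S5]{mt} and \cite{maher}. We choose the constants to work
also for the reflected walk, whose law at time $n$ is that of $Z_n^{-1}$.
\end{fact}

\begin{lemma}\label{tails}
The following hold for the walk and for the reflected walk.
\begin{enumerate}
\item[(a)] There is a $\theta<1$ such that $\PP(xZ_n\in N)\le C_r\theta^n$ for
all $x\in G$ and all sets $N$ of $\rho$-diameter at most $r$. Here $\theta$ does
not depend on $r$. In particular, $\mu^n(g)\le C\theta^n$.
\item[(b)] For $g\in G$, put
$M_g=\sup_{i\ge0}\bigl(\rho(1,g)+ci-\rho(1,gZ_i)\bigr)$. Then
$\PP(M_g\ge t)\le Ce^{-t/C}$. If $1$ is $K$-thick toward $g$, then it is
$(K+M_g)$-thick toward every $gZ_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $x'\in x^{-1}N$. If $xZ_n\in N$, then $(x'|Z_n)_1\ge\rho(1,Z_n)-r$. So
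either $\rho(1,Z_n)\le2cn$ or $(x'|Z_n)_1\ge2cn-r$, and Fact~\ref{walk} applies.

(b) The $i$th term of the supremum is
$$\bigl(2ci-\rho(1,Z_i)\bigr)+\bigl(2(g^{-1}|Z_i)_1-ci\bigr).$$
The first bracket can exceed $t>0$ only if $i>t/2c$, and does so with probability
at most $Ce^{-i/C}$. The second exceeds $t$ with probability at most
$Ce^{-(t+ci)/2C}$. Summing over $i$ gives the tail bound. For the last claim,
extend the given path to $g$ by $gZ_1,\dots,gZ_n$.
\end{proof}

\begin{fact}\label{green}
The Green function $\Gr(x,y)=\sum_n\mu^n(x^{-1}y)$ is the total weight of the
paths from $x$ to $y$, where the {\em weight} of a path is the product of the
$\mu$-masses of its steps. The probability of ever visiting $y$ from $x$ is
$e^{-d_\mu(x,y)}=\Gr(x,y)/\Gr(1,1)$. The function $d_\mu$ is left-invariant and
satisfies the triangle inequality, though it may be asymmetric. Admissibility
gives $d_\mu(1,g)\le C|g|$. As balls grow at most exponentially, there is
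therefore a $\kappa$ such that, for all $r\ge0$,
\begin{equation}\label{harnack}
\sum_{|p^{-1}a|\le r}\Gr(y,a)\le e^{\kappa r}\Gr(y,p),\qquad
\sum_{|p^{-1}b|\le r}\Gr(b,z)\le e^{\kappa r}\Gr(p,z).
\end{equation}
Finally, $\frac1n\EE\,d_\mu(1,Z_n)\to h$ by \cite{bhm1}. By subadditivity,
$\EE\,d_\mu(1,Z_n)\ge nh$ for every $n$.
\end{fact}

\subsection{A thin triangle theorem at thick points}

The goal of this section is the following.

\begin{thma}
\begin{enumerate}
\item[]
\item[(i)] Let $0<\eps<1$. If $p$ is $K$-thick toward $y$ and $(y|x)_p\le K$,
then
$$d(y,x)\ge d(y,p)+(1-\eps)\,d(p,x)-C_\eps K.$$
\item[(ii)] If $p$ is $K$-thick between $y$ and $z$, then for both $\delta=d$ and
$\delta=d_\mu$,
$$0\le\delta(y,p)+\delta(p,z)-\delta(y,z)\le CK.$$
\end{enumerate}
\end{thma}

\begin{remark}
Part (i) contains the analog of Duchin's inequality. Suppose that $p$ is
$K$-thick between $y$ and $z$ and lies on a $d$-geodesic joining them, and let
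$x$ satisfy $d(y,x)=d(y,p)$. By Fact~\ref{tree}(a), one of $(y|x)_p$ and
$(z|x)_p$ is at most $K+\Delta$. In either case
$$d(p,x)\le2\bigl(d(y,x)+d(x,z)-d(y,z)\bigr)+CK.$$
\end{remark}

Where Duchin uses intersection numbers, we use the fact that two paths crossing
the same stretch of $X$ quickly must come close in $G$. This mechanism is due to
Sisto \cite{sisto} and Mathieu--Sisto \cite{ms}; the latter use it to prove
deviation inequalities for word and Green metrics, and (ii) is a deterministic
relative of those. See also \cite{choi2},\cite{dy1}. We give proofs of the forms
we need.

\begin{lemma}\label{encounter}
There is an integer $R>2\Delta$ such that for every $\Lambda$ there is a
$D(\Lambda)$ with the following property. If
$$\rho(a,a'),\ \rho(b,b')\le2\Delta,\qquad\rho(a',b')\ge R-2\Delta,\qquad
|a^{-1}b|,\ |a'^{-1}b'|\le\Lambda,$$
then $|a^{-1}a'|\le D(\Lambda)$.
\end{lemma}

\begin{proof}
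Choose $R$ so that acylindricity, with displacement $4\Delta$, applies to pairs
at distance at least $R-2\Delta$. Translate so that $a=1$. There are finitely
many possibilities for $b$ and for $s=a'^{-1}b'$; fix both. If $a'$ and $a''$ are
two solutions, then $a''a'^{-1}$ moves each of $a'$ and $a's$ by at most
$4\Delta$. So there are finitely many solutions.
\end{proof}

\begin{lemma}\label{detour}
Let $\eps>0$ and let $p$ be $K$-thick toward $y$. Every path $x_0,\dots,x_n=y$
with $\rho(p,x_0)\le K$ has a vertex $x_i$ with
$$|p^{-1}x_i|\le\eps i+C_\eps K.$$
\end{lemma}

\begin{proof}
We may take $K$ to be an integer. Let $p_0,\dots,p_m$ be a path witnessing
thickness, let $\gamma$ be an $X$-geodesic from $p$ to $y$, and set
$t_j=K+\Delta+1+jR$. By thickness there is a constant $B=B(c,R,\Delta)$ such that
\begin{equation}\label{early}
\rho(p,p_l)\le t_j+\Delta\quad\implies\quad l\le B(j+K).
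\end{equation}
If $t_0>\rho(p,y)$, this gives $|p^{-1}y|\le BK$, and we take $i=n$. So assume
$t_0\le\rho(p,y)$.

For each $j$ with $t_j\le\rho(p,y)$, let $i_j$ and $m_j$ be the first times at
which $(x_i)$ and $(p_l)$ come within $\rho$-distance $\Delta$ of $\gamma(t_j)$.
These exist by Fact~\ref{tree}(b). To apply it to $(x_i)$, prefix an $X$-geodesic
from $p$ to $x_0$; this prefix stays more than $\Delta$ from $\gamma(t_j)$. Both
sequences of times are increasing. Indeed, stop either path when it first comes
within $\Delta$ of $\gamma(t_{j+1})$ and append a geodesic to that point. The
result passes within $\Delta$ of $\gamma(t_j)$, and the appended piece does not,
since $R>2\Delta$.

Put $\Lambda=B+B/\eps$. Let $J$ be the least $j\ge0$ such that either
$t_{j+1}>\rho(p,y)$, or both $i_{j+1}-i_j$ and $m_{j+1}-m_j$ are at most
$\Lambda$. Then $i_J+m_J\ge\Lambda J$, while $m_J\le B(J+K)$ by \eqref{early}.
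Hence
$$BJ\le\eps i_J+\eps BK.$$
In the first alternative take $i=n\ge i_J$; by \eqref{early},
$|p^{-1}x_n|\le B(J+1+K)$. In the second take $i=i_J$. Lemma~\ref{encounter},
applied to $p_{m_J},p_{m_{J+1}}$ and $x_{i_J},x_{i_{J+1}}$, gives
$|p^{-1}x_i|\le B(J+K)+D(\Lambda)$. Either bound is at most $\eps i+C_\eps K$.
\end{proof}

\begin{proof}[Proof of Theorem A]
(i) Take a track $x=x_0,\dots,x_n=y$. By Fact~\ref{tree}(c) it comes within
$\rho$-distance $K+\Delta$ of $p$. Apply Lemma~\ref{detour} from that vertex
onward, with a small multiple of $\eps$. Using Fact~\ref{track}, we obtain a
vertex $x_i$ for which $r=d(x,x_i)$ and $s=d(p,x_i)$ satisfy
$s\le\frac\eps2r+C_\eps K$. Then
$$d(y,x)\ge d(y,x_i)+r-C\ge d(y,p)+r-s-C.$$
Now $r-s\ge(1-\eps)(r+s)-2C_\eps K$, and $r+s\ge d(p,x)$.

(ii) The lower bound is the triangle inequality. Every path from $y$ to $z$ has a
vertex $w$ with $\rho(p,w)\le K+\Delta$. For $\delta=d$, choose the path to be a
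track. Part (i) gives $d(y,w)\ge d(y,p)-CK$ and $d(z,w)\ge d(z,p)-CK$, and the
sum of the left sides is at most $d(y,z)+C$.

For $\delta=d_\mu$, fix $\eps$ with $\theta e^{2\kappa\eps}<1$. Given any path
from $y$ to $z$, apply Lemma~\ref{detour} backward and forward from $w$. This
produces a subpath, from $a$ to $b$ and of length $n$ say, with both $|p^{-1}a|$
and $|p^{-1}b|$ at most $\eps n+CK$. Summing over such $n,a,b$ and using
Lemma~\ref{tails}(a) and \eqref{harnack},
\begin{align*}
\Gr(y,z)&\le\sum_{n,a,b}\Gr(y,a)\,\mu^n(a^{-1}b)\,\Gr(b,z)\\
&\le\Gr(y,p)\,\Gr(p,z)\sum_nC\theta^ne^{2\kappa(\eps n+CK)}
\le e^{CK}\,\Gr(y,p)\,\Gr(p,z).
\end{align*}
Take logarithms.
\end{proof}

\section{Random Walk Application}

The argument has three steps. First, Theorem A and a fluctuation estimate show
that if $h=\ell v$, then $d_\mu-vd$ is bounded on thick elements. Next, we find
rails in mapping class groups and study both metrics along a rail. Finally, we
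pad elements of the rail to make them thick, and compare the estimates.

\subsection{Setup and probabilistic ingredients}

Define the {\em discrepancy}
$$W(g)=d_\mu(1,g)-v\,d(1,g),$$
so that $|W(g)|\le C|g|$.

\begin{lemma}\label{glue}
Let $g$ be $K$-thick, and let $P,Q$ be independent with laws $\mu^i,\mu^j$, where
$i,j\ge0$ are arbitrary. For both $\delta=d$ and $\delta=d_\mu$,
$$\EE\,\bigl|\delta(1,PgQ)-\delta(1,P)-\delta(1,g)-\delta(1,Q)\bigr|\le CK.$$
\end{lemma}

\begin{proof}
Let $K'\ge K$ be the least integer such that $1$ is $K'$-thick toward $P^{-1}$,
$Q$ and $gQ$, and such that $(g^{-1}|Q)_1$ and $(P^{-1}|gQ)_1$ are at most $K'$.
By Lemma~\ref{tails}(b) and Fact~\ref{walk}, conditioning on $Q$ for the last
product, $\EE K'\le K+C$. The point $1$ is $K'$-thick between $g^{-1}$ and $Q$,
and also between $P^{-1}$ and $gQ$. Apply Theorem A(ii) to both pairs.
\end{proof}

The next count uses a familiar supermultiplicativity argument (compare
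\cite{yang}), with Theorem A controlling the multiplicities.

\begin{lemma}\label{count}
Let $r\ge0$, and let $\mathcal P$ be the set of $p$ that are $K$-thick toward $1$
and have $r\le d(1,p)<r+1$. Then $\#\mathcal P\le e^{CK}e^{vr}$.
\end{lemma}

\begin{proof}
By Fact~\ref{walk} we can fix $t$ and $n$ so that, for any $p,g\in G$, some
$s\in\supp\mu^n$ satisfies
$$(p^{-1}|s)_1\le t,\qquad(g|s^{-1})_1\le t,\qquad\rho(1,s)>2t+\Delta.$$
Then $(s|sg)_1=\rho(1,s)-(g|s^{-1})_1>t+\Delta$. Fact~\ref{tree}(a) now gives
$(p^{-1}|sg)_1\le t+\Delta$. That is, $x=psg$ has $(1|x)_p\le t+\Delta$.

Suppose that $p,p'\in\mathcal P$ give rise to the same $x$, and say
$\rho(1,p)\le\rho(1,p')$. Both $(p|x)_1$ and $(p'|x)_1$ are at least
$\rho(1,p)-t-\Delta$, so $(1|p')_p\le t+2\Delta$. Theorem A(i), with $y=1$ and
$\eps=\frac12$, yields $d(p,p')\le CK$. Thus the map $(p,g)\mapsto x$ on
$\mathcal P\times G$ is at most $e^{CK}$-to-one. If $V(r')$ is the cardinality of
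the $d$-ball of radius $r'$, we conclude that
$$\#\mathcal P\cdot V(r')\le e^{CK}\,V(r'+r+C)\qquad\text{for all }r'\ge0.$$
Iterate $k$ times, take $k$th roots, and let $k\to\infty$.
\end{proof}

We can now prove our substitute for the rigidity theorems of
\cite{bhm2},\cite{gmm},\cite{dg}. It needs no boundary theory.

\begin{proposition}\label{rigid}
If $h=\ell v$, then $|W(g)|\le CK$ for every $K$-thick element $g$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{small}
\EE\,|W(Z_n)|\le C\log n\qquad(n\ge2).
\end{equation}
By Lemma~\ref{glue} with $g=1$, the sequence $\EE\,d(1,Z_n)-C$ is superadditive,
so $\EE\,d(1,Z_n)\le n\ell+C$. Together with Fact~\ref{green} and $h=\ell v$,
this gives $\EE\,W(Z_n)\ge-C$. It remains to bound the positive part $W^+$.

By Lemma~\ref{tails}(b), there is an event $\Omega_n$ of probability at least
$1-1/n$ on which $Z_n$ is $(C\log n)$-thick toward $1$. Since
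$\mu^n(p)\le e^{-d_\mu(1,p)}$ and $d(1,Z_n)\le Cn$, Lemma~\ref{count} gives
$$\EE\bigl[e^{W(Z_n)}\mathbf 1_{\Omega_n}\bigr]\le\sum_pe^{-v\,d(1,p)}\le n^C,$$
where $p$ runs over the values of $Z_n$ on $\Omega_n$. By Jensen's inequality,
$\Omega_n$ contributes at most $\log(1+n^C)$ to $\EE\,W^+(Z_n)$. Its complement
contributes at most $C$. This proves \eqref{small}.

Now let $g$ be $K$-thick, and choose $m\ge1$ with $\mu^m(g)>0$. Fix $m_0\ge1$,
independent of $g$, with $\mu^{m_0}(1)>0$. Dividing $m$ by $m_0$ with remainder,
we find $g'$ with $\mu^m(g')>0$ and $|g'|\le m_0$. This $g'$ is $m_0$-thick and
has $|W(g')|\le C$.

Write $Z_{km}=Y_1\cdots Y_k$ with the $Y_i$ independent of law $\mu^m$, and set
$$\xi_i=\frac{\mathbf 1_{Y_i=g}}{\mu^m(g)}-\frac{\mathbf 1_{Y_i=g'}}{\mu^m(g')},
\qquad\Xi_k=\xi_1+\dots+\xi_k.$$
With $P=Y_1\cdots Y_{i-1}$ and $Q=Y_{i+1}\cdots Y_k$, we have
$$\EE\bigl[W(Z_{km})\,\xi_i\bigr]=\EE\,W(PgQ)-\EE\,W(Pg'Q).$$
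By Lemma~\ref{glue} this is within $CK$ of $W(g)$, where $C$ does not depend on
$g,m,i$ or $k$. Hence $\frac1k\EE[W(Z_{km})\,\Xi_k]$ is within $CK$ of $W(g)$.

Keep $g$ fixed and let $k\to\infty$. The $\xi_i$ are independent, bounded and
centered, so by Hoeffding's inequality $\PP(|\Xi_k|>k^{2/3})$ decays faster than
any power of $k$. Since $|W(Z_{km})\,\Xi_k|=O(k^2)$, estimate \eqref{small} gives
$$\bigl|\EE[W(Z_{km})\,\Xi_k]\bigr|\le Ck^{2/3}\log(km)+o(1)=o(k).$$
Therefore $|W(g)|\le CK$.
\end{proof}

To bring this to bear on an arbitrary element, we pad it.

\begin{lemma}\label{pad}
There is a $K_0$ such that for every $u\in G$ there are $x,z\in G$ for which $x$,
$z$ and $xuz$ are $K_0$-thick and $(x^{-1}|uz)_1\le K_0$.
\end{lemma}

\begin{proof}
Let $x,z$ be the endpoints of independent walks of length $n$, where
$cn\ge2|u|$. By Lemma~\ref{tails}(b) and Fact~\ref{walk}, the conditions on $x$,
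on $z$ and on the Gromov product fail with probability at most $Ce^{-K_0/C}$.

Outside an event of probability $Ce^{-K_0/C}+Ce^{-n/C}$, the trajectory $(x_i)$
leading to $x$ has $\rho(1,x_i)\ge ci-K_0/2$ and $\rho(1,x)>2cn$. Extend it by a
shortest word for $u$. The new vertices are at $\rho$-distance at least
$2cn-|u|\ge c(n+|u|)$ from $1$, so $1$ is $(K_0/2)$-thick toward $xu$. By
Lemma~\ref{tails}(b), conditionally on $x$, it is $K_0$-thick toward $xuz$ except
with probability $Ce^{-K_0/C}$. The reflected walk treats $z^{-1}u^{-1}x^{-1}$ in
the same way. For $K_0$ large, independently of $u$, and $n$ large, the failure
probabilities sum to less than one.
\end{proof}

\subsection{Mapping class ingredients}

\begin{definition}
A {\em rail} in $G$ is a subgroup $A\cong\Z^k$, $k\ge2$, together with a
Lipschitz function $q:G\to\R$, such that
\begin{enumerate}
\item $q|_A$ is a nonzero homomorphism; and
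\item there is an $R_0$ such that, for each $s\in G$, the set
$$E_s=\{g\in G:|q(gs)-q(g)|>R_0\}$$
lies in finitely many cosets $Ag$.
\end{enumerate}
\end{definition}

The model is generated by a Dehn twist and a pseudo-Anosov map of the
complementary subsurface, with $q$ recording progress along the pseudo-Anosov
axis. To verify this we use two standard facts. In both, $Y$ is a connected
essential subsurface that is neither an annulus nor a pair of pants, and
$\Mod(Y)$ treats boundary components as punctures.

\begin{fact}\label{wpd}
The curve graph $\CC(Y)$ is hyperbolic, and the orbits of a pseudo-Anosov
$f\in\Mod(Y)$ are quasigeodesics \cite{mm1}. Given $o\in\CC(Y)$ and $r$, there is
a $k$ such that only finitely many elements of $\Mod(Y)$ move both $o$ and $f^ko$
by at most $r$ \cite{bf},\cite{bowditch}. (In complexity one, $\CC(Y)$ is the
Farey graph and these statements are classical.)
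\end{fact}

\begin{fact}\label{links}
A complete marking $\mathfrak m$ has a projection to $\CC(Y)$, of uniformly
bounded diameter and natural under mapping classes. There is an $M$, depending
only on the surface, such that for any two complete markings only finitely many
$Y$ have projections more than $M$ apart \cite[Lemma 6.2 and Theorem 6.12]{mm2}.
\end{fact}

\begin{proposition}\label{rails}
The finite-index subgroups and Torelli groups of Theorem B are finitely generated
and acylindrically hyperbolic, and they contain rails.
\end{proposition}

\begin{proof}
Finite generation is classical for mapping class groups and is Johnson's theorem
\cite{johnson} for Torelli groups. Each group contains independent pseudo-Anosov
elements, so it is acylindrically hyperbolic by \cite{bowditch}.

We first choose a curve $\alpha$, a component $Y$ of its complement, a nontrivial
power $T\in G$ of the twist about $\alpha$, and an $f\in G$ that is supported on
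$Y$ and pseudo-Anosov there, so that
\begin{equation}\label{kernel}
\langle T\rangle\text{ has finite index in the kernel of }\Stab_G(Y)\to\Mod(Y).
\end{equation}
(See \cite{fm} for these kernels.) For a finite-index subgroup, let $\alpha$ be
nonseparating if the genus is positive, and let it surround two punctures
otherwise. The complement has a component $Y$ of complexity at least one, and the
kernel in the full mapping class group is generated by a twist or a half-twist.
Suitable powers $T$ and $f$ lie in $G$. For the Torelli group, let $\alpha$ cut
off a one-holed torus and let $Y$ be the other side. Thurston's construction,
applied to two separating curves that fill $Y$, supplies $f$. A class supported
on the one-holed torus and trivial on homology is a power of the twist about
$\alpha$, which gives \eqref{kernel}.

Let $A=\langle f,T\rangle\cong\Z^2$. Fix a marking $\mathfrak m$, let $\pi(g)$ be
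a vertex in the projection of $g\mathfrak m$ to $\CC(Y)$, and put $o=\pi(1)$. Let
$q(g)$ be an integer $n$ for which $f^no$ is closest to $\pi(g)$. By
Facts~\ref{wpd} and~\ref{links}, $q$ is Lipschitz. Since $T$ acts trivially on
$\CC(Y)$, we have $q(f^nT^j)=n+O(1)$. After a bounded change of $q$ on $A$, we
have $q(f^nT^j)=n$.

By hyperbolicity there is an $r$ with this property: for every $k$, a geodesic
whose endpoints project sufficiently far apart on $\{f^no\}$ passes within $r$ of
both $f^no$ and $f^{n+k}o$, for some $n$. Choose $k$ by Fact~\ref{wpd} for
displacement $2r$. Then choose $R_0$ large in terms of $k$ and $M$.

Fix $s$. If $g\in E_s$, then $\mathfrak m$ and $s\mathfrak m$ have projections
more than $M$ apart in $\CC(g^{-1}Y)$. By Fact~\ref{links}, $E_s$ therefore lies
in finitely many cosets $\Stab_G(Y)g_0$. Fix one, and fix a geodesic $\sigma$
from $\pi(g_0)$ to $\pi(g_0s)$. If $g=\phi g_0\in E_s$ with $\phi\in\Stab_G(Y)$,
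the endpoints of $\phi\sigma$ are uniformly close to $\pi(g)$ and $\pi(gs)$. So
for some $n$, the element $f^{-n}\phi$ carries some pair of vertices of $\sigma$
to within $r$ of $o$ and $f^ko$, respectively. There are finitely many pairs of
vertices. Two elements that do this to the same pair differ by one that moves $o$
and $f^ko$ by at most $2r$. Hence the elements $f^{-n}\phi$ have finitely many
images in $\Mod(Y)$. By \eqref{kernel}, the elements $g$ lie in finitely many
cosets of $A$.
\end{proof}

For the rest of the paper, $(A,q)$ is any rail in $G$, and constants may depend
on it. Rescale $q$ to be $1$-Lipschitz for $|\cdot|$, and let $N_D$ be the
$D$-neighborhood of $A$ in the word metric. A subgroup acting acylindrically on a
hyperbolic space has bounded orbits, is virtually cyclic, or contains a
nonabelian free group \cite[Theorem 1.1]{osin}. So $A$, and each $N_D$, is
$\rho$-bounded.

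We will use condition (2) in the following form. For every $\eps>0$ there is a
$D$ such that each path $x_0,\dots,x_n$ with $x_1,\dots,x_{n-1}\notin N_D$
satisfies
\begin{equation}\label{slow}
|q(x_n)-q(x_0)|\le\eps n+D.
\end{equation}
To see this, take a positive integer $L\ge R_0/\eps$, and take $D\ge R_0+2$ so
large that $E_s\subset N_D$ whenever $|s|\le L$. Then cut the interior of the
path into pieces of length at most $L$.

The cheapest rate at which $q$ can be increased along $A$ is
$$\tau=\inf\{d(1,u)/q(u):u\in A,\ q(u)>0\}.$$
Thus $d(1,u)\ge\tau q(u)$ for all $u\in A$. The next two lemmas show that $d$
attains its optimal rate up to a bounded error, and that the Green metric cannot
do so, even with padding.

\begin{lemma}\label{attain}
There is a $C$ such that $d(1,u)\le\tau q(u)+C$ for infinitely many $u\in A$.
\end{lemma}

\begin{proof}
Let $0<\eta\le1$. By taking powers, we find $u\in A$ with $q(u)$ as large as we
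like and $d(1,u)\le(\tau+\eta)q(u)$. A track from $1$ to $u$ has length at most
$C_1q(u)$, with $C_1$ independent of $\eta$. Fix $D$ as in \eqref{slow} for
$\eps=1/(2C_1)$. By \eqref{slow}, the visits of the track to $N_D$ cut it into at
least $q(u)/(2D)$ pieces.

Given an integer $m\ge1$, take $\eta=1/(4Dm)$ and $q(u)\ge2Dm$. Group the pieces
into $k\ge\eta q(u)$ consecutive blocks, each containing at least $m$ pieces.
Move the endpoints of the blocks to points of $A$ within distance $D$, keeping
$1$ and $u$ in place. This writes $u=u_1\cdots u_k$ with $u_j\in A$. By
Fact~\ref{track}, $d(1,u_j)\ge m/C-C$ for each $j$, and
$$\sum_{j=1}^k\bigl(d(1,u_j)-\tau q(u_j)\bigr)\le d(1,u)+Ck-\tau q(u)\le(C+1)k,$$
with $C$ independent of $m$. So some $u_j$ has $d(1,u_j)\le\tau q(u_j)+C+1$. Let
$m\to\infty$.
\end{proof}

\begin{fact}\label{renewal}
Let $\nu$ be a probability measure on $\Z^k$, $k\ge2$, whose support generates
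$\Z^k$ and whose random walk is transient. Then $\sum_n\nu^n(u)\to0$ as
$u\to\infty$. No moment assumption is needed. This is the renewal theorem in
dimension at least two \cite[\S24]{spitzer}.
\end{fact}

\begin{lemma}\label{decay}
Suppose that $\lambda\ge0$ and $d_\mu(1,u)\ge\lambda q(u)$ for all $u\in A$. Fix
$K$. Then
$$e^{\lambda q(u)}\,\frac{\Gr(y,uz)}{\Gr(y,1)\,\Gr(1,z)}\longrightarrow0
\qquad\text{as }u\to\infty\text{ in }A,$$
uniformly over all $y,z$ such that $1$ is $K$-thick toward $y$ and toward $z$,
and $(y|uz)_1\le K$.
\end{lemma}

\begin{proof}
We begin without padding. The function $H(u)=e^{\lambda q(u)}\Gr(1,u)$ is bounded
on $A$ by hypothesis. Let $\nu_0(u)$ be the probability that the walk returns to
$A$ and first does so at $u$, and put $\nu(u)=e^{\lambda q(u)}\nu_0(u)$. Since
$q|_A$ is a homomorphism, $H=\sum_{n\ge0}\nu^n$. Since $H>0$, the support of
$\nu$ generates $A$.

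The total mass of $\nu$ is at most one. Otherwise some finitely supported
restriction of $\nu$ would have mass greater than one. Its convolution powers
would put exponentially growing mass on polynomially many points, and $H$ would
be unbounded. If the mass is less than one, $H$ is summable. If it equals one,
Fact~\ref{renewal} applies, because $H$ is finite. In both cases $H(u)\to0$ as
$u\to\infty$.

Choose $\eps\in(0,1)$ with
$$\beta:=\theta e^{2(\kappa+\lambda)\eps}<1,$$
and then $D$ as in \eqref{slow}. In the rest of this proof, constants may depend
on $\lambda,\eps,D$ and $K$. By the decay of $H$ and \eqref{harnack}, there is a
bounded nonincreasing function $\psi:\R\to(0,\infty)$, tending to zero at
$+\infty$, such that
\begin{equation}\label{psi}
\Gr(w,w')\le e^{-\lambda(q(w')-q(w))}\,\psi\bigl(|w^{-1}w'|\bigr)
\qquad(w,w'\in N_D).
\end{equation}
We split the paths from $y$ to $uz$ into two classes.

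{\em Paths that meet $N_D$.} Let $w$ and $w'$ be the first and last vertices in
$N_D$. They are at bounded $\rho$-distance from $1$ and from $u$. Apply
Lemma~\ref{detour} backward from $w$ with $p=1$, and forward from $w'$ with
$p=u$. We get a vertex $a$ that comes $i$ steps before $w$, and a vertex $b$ that
comes $j$ steps after $w'$, with
$$|a|\le\eps i+C,\qquad|u^{-1}b|\le\eps j+C.$$
Estimate \eqref{slow} applies from $a$ to $w$ and from $w'$ to $b$. As $q$ is
$1$-Lipschitz, we get
$$q(w)\le2\eps i+C,\qquad q(u)-q(w')\le2\eps j+C.$$
Also $|w^{-1}w'|\ge|u|-2i-2j-C$. So \eqref{psi} gives
$$\Gr(w,w')\le Ce^{-\lambda q(u)}e^{2\lambda\eps(i+j)}\,\psi(|u|-2i-2j-C).$$
The paths with given $i,j,a,w,w',b$ have total weight at most
$$\Gr(y,a)\,\mu^i(a^{-1}w)\,\Gr(w,w')\,\mu^j(w'^{-1}b)\,\Gr(b,uz).$$
Insert the bound for $\Gr(w,w')$. Sum over $w,w'\in N_D$ by
Lemma~\ref{tails}(a), using the reflected walk for $w'$, and then over $a,b$ by
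\eqref{harnack}. The weight of the whole class is at most
$$Ce^{-\lambda q(u)}\,\Gr(y,1)\,\Gr(1,z)\sum_{i,j\ge0}\beta^{i+j}\,
\psi(|u|-2i-2j-C).$$
The sum tends to zero as $u\to\infty$, by dominated convergence.

{\em Paths that miss $N_D$.} By Fact~\ref{tree}(c), such a path still has a
vertex at bounded $\rho$-distance from $1$, and hence from $u$. Apply
Lemma~\ref{detour} in both directions from that vertex. We get a subpath from $a$
to $b$, of length $n$ say, with $|a|+|u^{-1}b|\le\eps n+C$. Then $|u|\le2n+C$,
and $q(u)\le2\eps n+C$ by \eqref{slow}. Summing
$\Gr(y,a)\,\mu^n(a^{-1}b)\,\Gr(b,uz)$ over these $n,a,b$, we bound the weight of
this class by
$$Ce^{-\lambda q(u)}\,\Gr(y,1)\,\Gr(1,z)\sum_{n\ge(|u|-C)/2}\beta^n.$$
This sum also tends to zero.
\end{proof}

\subsection{Putting the ingredients together}

Suppose that $G$ contains a rail and, for contradiction, that $h=\ell v$. For
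each $u\in A$ choose $x,z$ by Lemma~\ref{pad}, and put $y=x^{-1}$. For $\delta=d$
and $\delta=d_\mu$, define the {\em padded length}
$$\widehat\delta(u)=\delta(y,uz)-\delta(y,1)-\delta(1,z).$$
By the triangle inequality, $\widehat\delta(u)\le\delta(1,u)$. Moreover
$\widehat d_\mu(u)-v\widehat d(u)=W(xuz)-W(x)-W(z)$, so Proposition~\ref{rigid}
gives
\begin{equation}\label{match}
\bigl|\widehat d_\mu(u)-v\widehat d(u)\bigr|\le C\qquad(u\in A).
\end{equation}

\begin{lemma}\label{calibrate}
Under these assumptions, $d_\mu(1,u)\ge v\tau q(u)$ for all $u\in A$.
\end{lemma}

\begin{proof}
A track from $y$ to $uz$ has a vertex $w$ with $\rho(1,w)\le K_0+\Delta$. Since
$A$ is $\rho$-bounded, $\rho(u,w)\le C$. Apply Theorem A(i) at $1$ and at $u$:
\begin{align*}
d(y,uz)&\ge d(y,w)+d(w,uz)-C\\
&\ge d(y,1)+d(1,z)+(1-\eps)\bigl(d(1,w)+d(w,u)\bigr)-C_\eps.
\end{align*}
So $\widehat d(u)\ge(1-\eps)\,d(1,u)-C_\eps$. By \eqref{match},
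$$d_\mu(1,u)\ge\widehat d_\mu(u)\ge(1-\eps)\,v\tau q(u)-C_\eps$$
for every $u\in A$. Apply this to $u^n$ and use $d_\mu(1,u^n)\le n\,d_\mu(1,u)$.
Let $n\to\infty$, and then $\eps\to0$.
\end{proof}

Lemma~\ref{decay} now applies with $\lambda=v\tau$ and $K=K_0$. It says that
$$\widehat d_\mu(u)-v\tau q(u)\longrightarrow+\infty
\qquad\text{as }u\to\infty\text{ in }A.$$
But for the infinitely many $u$ given by Lemma~\ref{attain}, estimate
\eqref{match} shows that
$$\widehat d_\mu(u)\le v\,d(1,u)+C\le v\tau q(u)+C.$$
This is a contradiction, so $h\ne\ell v$. With the fundamental inequality and
Proposition~\ref{rails}, we have proved:

\begin{thmb}
If a finitely generated acylindrically hyperbolic group contains a rail, then
$h<\ell v$ for every geometric metric and every admissible, finitely supported
measure. This applies to finite-index subgroups of $\Mod(\Sigma_{g,n})$ when
$3g-3+n\ge2$, and to Torelli groups of closed surfaces of genus at least three.
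\end{thmb}

\begin{corollary}\label{braid}
On the braid group $B_m$ with $m\ge4$, we have $h<\ell v$ for every word metric
and every admissible, finitely supported measure.
\end{corollary}

\begin{proof}
The quotient of $B_m$ by its center has finite index in $\Mod(\Sigma_{0,m+1})$
\cite{fm}. Push the generators and the measure forward, and mark the resulting
invariants with bars. Then $\bar\ell\le\ell$ and $\bar v\le v$. A braid is
determined by its image and its exponent sum, and the exponent sum of $Z_n$ takes
$O(n)$ values, so $h=\bar h$. By Theorem B, $h=\bar h<\bar\ell\bar v\le\ell v$.
\end{proof}

\end{document}
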